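\documentclass[12pt]{article}
\usepackage{amssymb,amsmath,amsthm,enumerate}
\usepackage[margin=1.25in]{geometry}
\usepackage{hyperref}

\newcommand{\R}{\mathbb{R}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\czm}{\mu_{CZ}}
\newcommand{\Mt}{\widetilde{M}}
\newcommand{\calM}{\mathcal{M}}
\newcommand{\calE}{\mathcal{E}}
\newcommand{\ind}{\operatorname{ind}}
\newcommand{\rot}{\operatorname{rot}}
\newcommand{\slk}{\operatorname{sl}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\theoremstyle{definition}
\newtheorem{definition}[theorem]{Definition}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\title{Contractible Reeb orbits in dimension three:\\ index two is the only obstruction}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
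\maketitle

\begin{abstract}
Cylindrical contact homology was proposed for contact forms without contractible Reeb orbits of degree $-1$, $0$ or $1$. We determine what this hypothesis means in dimension 3. Every Reeb flow on a closed 3-manifold, degenerate or not, falls into exactly one of three classes: it has a contractible orbit of rotation number exactly one, or it has no contractible orbit at all, or it is a dynamically convex flow on a quotient of $S^3$. Thus excluding the single Conley-Zehnder index 2 already implies dynamical convexity, and when the fundamental group is infinite, dynamical convexity is equivalent to hypertightness. We also show that, in the absence of orbits of rotation number one, every sphere in the universal cover bounds a ball whose interior contains no compact invariant set. In particular the theorem of Eliashberg and Hofer on trapped orbits holds in the universal cover of every closed contact 3-manifold with infinite fundamental group.
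\end{abstract}

\tableofcontents

\section{Motivation and results}\label{intro}

The cylindrical contact homology of Eliashberg, Givental and Hofer \cite{EGH} comes with a hypothesis. Contractible Reeb orbits of degree $1$ are excluded so that $\partial^2=0$, and those of degree $0$ and $-1$ are excluded so that continuation maps and chain homotopies exist. In dimension 3 the theory has been built for a succession of classes of contact forms satisfying this hypothesis. Nelson treated dynamically separated forms \cite{Ne}. Hutchings and Nelson defined the differential for dynamically convex forms, under a technical condition on orbits of index 3 \cite{HN16}. Invariance was proved for hypertight forms by Bao and Honda \cite{BH}, and by Hutchings and Nelson, who also gave an integral lift \cite{HN22}.

From the definitions there appears to be a hierarchy, each step of which calls for new analysis:
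\begin{equation}\label{hierarchy}
\begin{array}{c}
\text{hypertight}\ \Longrightarrow\ \text{dynamically convex}\ \Longrightarrow\ \text{no degree } -1,0,1\\[2pt]
\Longrightarrow\ \text{no degree } 1 .
\end{array}
\end{equation}
This paper shows that the hierarchy collapses. The last two arrows can always be reversed. The first can be reversed on every closed 3-manifold which is not covered by $S^3$. These statements follow from a trichotomy valid for all three-dimensional Reeb flows, with no genericity assumption.

\medskip
\noindent\textbf{Organization of the article.} The remainder of Section \ref{intro} states the results and compares them with earlier work. Section \ref{bishop} collects what we need about holomorphic discs with boundary on a surface. Section \ref{fillbreak} proves the main alternative: such discs either fill the surface while avoiding a prescribed invariant set, or break along an orbit of rotation number one. Section \ref{spheres} settles the case of infinite fundamental group, and Section \ref{twist} the case of finite fundamental group.

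\subsection{Rotation numbers and unit orbits}

Throughout, $M$ is a closed connected 3-manifold, $\Mt$ is its universal cover, and $\lambda$ is a smooth contact form with contact structure $\xi=\ker\lambda$ and Reeb vector field $R$. A \textbf{closed orbit} need not be simple. Its \textbf{action} is its period.

A disc spanning a contractible closed orbit $\gamma$ gives a trivialization of $\xi$ along $\gamma$. In it the linearized flow is a path in $\mathrm{Sp}(2)$, whose translation number, measured in full turns, is the \textbf{rotation number} $\rho(\gamma)\in\R$. Changing the disc changes $\rho(\gamma)$ by an integer. If $\gamma$ is nondegenerate, its Conley-Zehnder index and its degree are
\[
\czm(\gamma)=\lfloor\rho(\gamma)\rfloor+\lceil\rho(\gamma)\rceil,\qquad |\gamma|=\czm(\gamma)-1 .
\]
For degenerate orbits one uses the lower semicontinuous extension of $\czm$. In both cases $\czm(\gamma)\ge3$ if and only if $\rho(\gamma)>1$.

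\begin{definition}
The form $\lambda$ is \textbf{hypertight} if it has no contractible closed orbit. It is \textbf{dynamically convex} if $c_1(\xi)$ vanishes on $\pi_2(M)$ and every contractible closed orbit has $\rho>1$. A \textbf{unit orbit} is a contractible closed orbit with $\rho=1$ for some spanning disc.
\end{definition}

A nondegenerate unit orbit is the same thing as a contractible orbit of Conley-Zehnder index 2, that is, of degree 1.

\subsection{Summary of main results}

\begin{theorem}[Trichotomy]\label{main}
Let $\lambda$ be any contact form on a closed connected 3-manifold $M$. Exactly one of the following holds.
\begin{enumerate}[\em (i)]
\item $\lambda$ has a unit orbit.
\item $\pi_1(M)$ is infinite and $\lambda$ is hypertight. Moreover, no forward or backward trajectory of the lifted flow stays in a compact subset of $\Mt$.
\item $\pi_1(M)$ is finite and $\lambda$ is dynamically convex.
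\end{enumerate}
\end{theorem}

For example, on $T^3$ or on a hyperbolic manifold, a single contractible orbit of any index forces a contractible orbit of rotation number exactly one. So does a trajectory trapped in a ball. On $S^3$, any orbit of index at most 1 forces such an orbit.

The case of infinite fundamental group comes from the following statement, which is also of interest for $S^3$.

\begin{theorem}[Spheres bound balls without invariant sets]\label{spherethm}
Suppose $\lambda$ has no unit orbit. Then $\Mt$ is diffeomorphic to $S^3$ or $\R^3$, and the lift of $\xi$ is tight. Every embedded 2-sphere in $\Mt$ bounds a ball whose interior contains no nonempty compact invariant set of the lifted flow.
\end{theorem}

The new assertion here is the last one. It says in particular that no sphere separates two compact invariant sets of a dynamically convex flow on $S^3$.

\subsection{Consequences for contact homology}

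\begin{corollary}\label{collapse}
For a nondegenerate contact form on a closed connected 3-manifold, the following are equivalent.
\begin{enumerate}[\em (a)]
\item No contractible closed orbit has degree $1$ for any spanning disc.
\item No contractible closed orbit has degree $-1$, $0$ or $1$ for any spanning disc.
\item The form is dynamically convex.
\end{enumerate}
If $\pi_1(M)$ is infinite, they are also equivalent to hypertightness.
\end{corollary}

\begin{proof}
The implications in (\ref{hierarchy}) give (c)$\Rightarrow$(b)$\Rightarrow$(a). If (a) holds, there is no unit orbit. Then $\pi_2(M)=0$ by Theorem \ref{spherethm}, and Theorem \ref{main} gives (c), as well as hypertightness when $\pi_1(M)$ is infinite.
\end{proof}

\begin{remark}[Invariance]
Let $\pi_1(M)$ be infinite. By Corollary \ref{collapse}, the constructions and invariance theorems of \cite{BH, HN22} apply to every contact form allowed by \cite{EGH}. The technical condition of \cite{HN16} is then vacuous, since there is no contractible orbit of index 3. The difficulties caused by branched covers of trivial cylinders over contractible orbits, described in \cite{Ne, HN16}, can therefore arise only on quotients of $S^3$.
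\end{remark}

In \cite{Ne}, a \textbf{dynamically separated} form is a nondegenerate form for which, among other requirements, the first contractible cover $\beta$ of a simple orbit satisfies $3\le\czm(\beta)\le5$ and $\czm(\beta^{k+1})=\czm(\beta^k)+4$ for all $k\ge1$. The next corollary shows that the action cutoff introduced in \cite{Ne} cannot be dispensed with in any example having contractible orbits.

\begin{corollary}\label{separated}
A dynamically separated contact form on a closed connected 3-manifold is hypertight.
\end{corollary}

The proof is at the end of Section \ref{twist}.

\subsection{Relation to earlier work}

The analysis we use is classical. Hofer \cite{H93} showed, by filling surfaces with holomorphic discs, that an overtwisted disc or an essential sphere forces a contractible orbit. Hofer, Wysocki and Zehnder \cite{HWZ96, HWZ99} added index estimates, and deduced that a dynamically convex form is tight and lives on a manifold with $\pi_2=0$. The index count in Section \ref{fillbreak} follows theirs.

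The idea of intersecting the discs with cylinders over Reeb trajectories is due to Eliashberg and Hofer \cite{EH}. They proved that a contact form on $\R^3$ which is standard outside a compact set, and has a trapped trajectory, has a closed orbit. Their boundary condition confines the discs, and it is not available in the universal cover of a closed manifold. We let the discs wander freely, and use only that they cannot touch an invariant set which misses their boundary. This also lets us treat closed orbits of high index as trapped sets, which is what separates Theorem \ref{main} from an existence statement. The theorem of \cite{EH} fails in all higher dimensions \cite{GRZ}.

On $S^3$ we rely on the unknotted orbit of \cite{HWZ96} and on the criterion of Hryniewicz and Salom\~ao \cite{HS} for it to bound a global surface of section. The lemma on disc maps in Section \ref{twist} uses maximal unlinked sets of fixed points, in the spirit of Le Calvez \cite{LC}. We do not claim it as new, and include a proof for completeness.

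\begin{remark}[What is not addressed]
We do not decide which contact structures admit hypertight forms. We also do not construct cylindrical contact homology in case (i) of Theorem \ref{main}; see \cite{dOS} for recent work in that direction. For the knot types of closed orbits in case (iii), see \cite{HSS, RH}.
\end{remark}

\section{Bishop's discs and their boundaries}\label{bishop}

This section is expository. Here and in Section \ref{fillbreak}, $(Y,\lambda)$ is a closed contact 3-manifold. Later it will be a finite cover of $M$.

\subsection{Standard surfaces}

Let $F$ be an embedded surface. A singular point of its characteristic foliation is \textbf{flat} if there are coordinates centered at this point in which
\begin{equation}\label{flat}
\lambda=dz+\tfrac12(x\,dy-y\,dx),\qquad F=\{z=0\}.
\end{equation}
A \textbf{standard sphere} is an embedded sphere with exactly two singular points $e_\pm$, both flat, such that all other leaves run from $e_+$ to $e_-$. A \textbf{standard disc} is an embedded disc with exactly one singular point $e_+$, which is flat, such that the boundary is a closed leaf and all other leaves run from $e_+$ and spiral onto the boundary. In either case let $F^*$ be the complement of the singular points in the interior of $F$. The space of leaves of $F^*$ is a circle, so a loop in $F^*$ has a \textbf{winding number}.

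The following is the usual consequence of the elimination lemma of Giroux and Fuchs and of the normal form near an elliptic point; see \cite{El92, H93, AH}.

\begin{lemma}\label{standard}
An overtwisted contact 3-manifold contains a standard disc. In a tight contact 3-manifold, every embedded sphere can be made standard by a $C^0$-small isotopy.
\end{lemma}

\subsection{The family of discs}

Fix a standard sphere or disc $F\subset Y$, and a compact invariant set $K\subset Y\setminus F$, possibly empty.Let $a$ be the $\R$-coordinate on $\R\times Y$. Choose an $\R$-invariant almost complex structure $J_0$ with $J_0\partial_a=R$ and $J_0\xi=\xi$, compatible with $d\lambda$ on $\xi$. In the charts (\ref{flat}), take $J_0|_\xi$ to be the lift of the complex structure of the plane $\zeta=x+iy$. Put
\[
O=(-1,-\tfrac12)\times(Y\setminus K).
\]
An almost complex structure $J$ is \textbf{admissible} if it is tamed by $d(e^a\lambda)$ and equals $J_0$ outside $O$. For such a $J$, the function $a$ is subharmonic on the part of any holomorphic curve lying in $\{a>-\frac12\}$. Also, the immersed surface $\R\times x(\R)$ is $J$-holomorphic for every trajectory $x$ in $K$. We call these surfaces the \textbf{sheets} of $\R\times K$.

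Near each singular point there are the \textbf{small discs}
\[
\zeta\longmapsto\left(\tfrac14(|\zeta|^2-r^2),\,\zeta,\,0\right),\qquad |\zeta|\le r,\quad 0<r\le r_0 ,
\]
which are $J$-holomorphic and have boundary on $\{0\}\times F^*$. Let $\calM$ be the connected component, containing the small discs at $e_+$, of the space of unparametrized $J$-holomorphic discs with boundary on $\{0\}\times F^*$.

The next lemma records the basic properties of this family. They depend only on the $J$-convexity of $\{0\}\times Y$ and on positivity of intersections; see \cite{El90, H93, Ye, AH}.

\begin{lemma}\label{facts}
Let $J$ be admissible.
\begin{enumerate}[\em (a)]
\item A nonconstant $J$-holomorphic disc with boundary on $\{0\}\times F$, possibly with negative interior punctures, has $a<0$ in its interior. Its boundary is positively transverse to $\xi$. Hence the boundary lies in $F^*$, has positive winding number, and is embedded if the winding number is one.
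\item $\calM$ is a 1-dimensional manifold. Its elements have Maslov index 2 and winding number one. A $C^\infty$ limit of elements of $\calM$ which is nonconstant belongs to $\calM$.
\item There is a neighborhood $U\subset F$ of the singular points such that every element of $\calM$ whose boundary meets $U$ is a small disc.
\end{enumerate}
\end{lemma}

The boundary of $u\in\calM$ bounds a disc in $F$. By Stokes' theorem,
\begin{equation}\label{energy}
\int u^*d(e^a\lambda)=\int_{\partial u}\lambda\ \le\ \calE:=\int_F|d\lambda| .
\end{equation}
The integral of $\lambda$ over a slice $u\cap\{a=c\}$ with $c\le-1$ is then at most $e\cdot\calE<3\calE$. So only closed orbits of action less than $3\calE$ can appear in limits.

\subsection{Compactness}

\begin{lemma}\label{compact}
Suppose all closed orbits of action at most $3\calE$ are nondegenerate. Any sequence in $\calM$ whose boundaries avoid $U$ has a subsequence which converges either in $\calM$, or to a holomorphic building of the following kind.
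\begin{enumerate}[\em (a)]
\item The top level is a single disc $u$ with embedded boundary and $s\ge1$ negative interior punctures.
\item Below each puncture is a genus zero $J_0$-holomorphic building. Each of its components has exactly one positive puncture, and together they form a spanning disc for the orbit at that puncture.
\end{enumerate}
\end{lemma}

\begin{proof}
By (\ref{energy}) we may apply the compactness theorem of symplectic field theory, in its version with boundary \cite{BEHWZ, Ab}. The limit is a building of arithmetic genus zero with one boundary circle.

By Lemma \ref{facts}(a), each nonconstant component with boundary has positive winding number. The total winding number is one, so there is exactly one such component $u$, and its boundary is embedded.

By Stokes' theorem, every other nonconstant component has a positive puncture. So $u$ is the only nonconstant component of the top level, and from any positive puncture one can move upward through the building to $u$. A component with two positive punctures, or a node between nonconstant components, would then close up a loop. This is impossible in genus zero, and stability excludes constant components.

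If $u$ has no punctures, the convergence is smooth and Lemma \ref{facts}(b) applies.
\end{proof}

\section{To fill or to break}\label{fillbreak}

The goal of this section is the following alternative. No nondegeneracy is assumed in its statement. Recall that a \textbf{minimal set} is a nonempty compact invariant set with no smaller such subset.

\begin{proposition}\label{alternative}
Let $F\subset Y$ be a standard sphere or disc, and let $K\subset Y\setminus F$ be a finite, possibly empty, union of minimal sets. At least one of the following holds.
\begin{enumerate}[\em (A)]
\item There is a unit orbit of action at most $3\int_F|d\lambda|$.
\item $F$ is a sphere, and the inclusion $F\hookrightarrow Y\setminus K$ is null-homotopic.
\end{enumerate}
\end{proposition}

\subsection{The discs avoid invariant sets}

\begin{lemma}\label{avoid}
No element of $\calM$ meets $\R\times K$. The same is true of the top level $u$ of any building in Lemma \ref{compact}.
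\end{lemma}

\begin{proof}
Let $v$ be a connected $J$-holomorphic curve with boundary on $\{0\}\times F$, and suppose $v(p)\in\R\times K$. Since $K\cap F=\emptyset$, the point $p$ is interior.

Consider the interior points having a neighborhood which $v$ maps into a sheet. This set is open. It is also closed in the interior, by unique continuation applied to a local piece of a sheet, because $K$ is closed and invariant. It is not the whole interior, since points near the boundary are mapped off $\R\times K$. So it is empty.

Therefore $p$ is an isolated intersection point of $v$ with a small embedded piece of the sheet through $v(p)$. Its local intersection number is positive. Hence every map $C^0$-close to $v$ near $p$ also meets $\R\times K$.

It follows that the set of discs in $\calM$ meeting $\R\times K$ is open. It is closed because $K$ is closed. It omits the smallest discs at $e_+$. As $\calM$ is connected, this set is empty. Finally, $u$ is a locally uniform limit of discs in $\calM$, so by the previous paragraph it avoids $\R\times K$ too.
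\end{proof}

\subsection{Numerics of the breaking}

In the next two lemmas, the index of each orbit in the building is computed using the spanning disc formed by the components below it.

\begin{lemma}\label{atleast2}
Every orbit appearing in a building of Lemma \ref{compact} has $\czm\ge2$.
\end{lemma}

\begin{proof}
We induct upward from the bottom level. Let $v$ be a component below the top level, with positive end $\gamma$ and negative ends $\gamma_1,\dots,\gamma_\ell$, where $\ell\ge0$. Assume $\czm(\gamma_i)\ge2$, equivalently $\rho(\gamma_i)\ge1$, for all $i$. The trivializations at the ends extend to a trivialization of $\xi$ over $v$.

Suppose first that $v$ has zero $d\lambda$-area. Then it is a branched cover of a trivial cylinder and $\ell\ge1$. So $\rho(\gamma)=\sum_i\rho(\gamma_i)\ge1$, and $\czm(\gamma)\ge2$.

Otherwise, the $\xi$-component of $dv$ has finitely many zeros, all positive. Let $w,w_1,\dots,w_\ell$ be the winding numbers of the asymptotic eigenfunctions at the ends. By \cite{HWZ95}, the number of zeros is $w-\sum_iw_i-(1-\ell)$, and
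\[
w\le\lfloor\czm(\gamma)/2\rfloor,\qquad w_i\ge\lceil\czm(\gamma_i)/2\rceil\ge1 .
\]
Thus $\lfloor\czm(\gamma)/2\rfloor\ge w\ge\ell+(1-\ell)=1$.
\end{proof}

\begin{lemma}\label{exactly2}
For generic admissible $J$, the top level $u$ of a building in Lemma \ref{compact} has exactly one puncture, and the orbit at that puncture has $\czm=2$.
\end{lemma}

\begin{proof}
The boundary of $u$ is embedded, and the interior of $u$ lies in $\{a<0\}$. So all points near the boundary are injective points. Since the images of the interior and of the boundary are disjoint, $u$ factors through a simple curve just as in the case without boundary; see \cite[\S3.2]{Ne}. The degree of this factorization is one, so the injective points of $u$ are dense.

The curve $u$ runs from $a=0$ to $a=-\infty$, and it avoids $\R\times K$ by Lemma \ref{avoid}. It therefore has an injective point in $O$. For a generic choice of $J$ on $O$, all curves with an injective point in $O$ are regular \cite{MS, We}. Hence $\ind(u)\ge0$.

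Let $\gamma_1,\dots,\gamma_s$ be the negative ends of $u$. Gluing the spanning discs to $u$ recovers the homotopy class of the discs in $\calM$, which have Maslov index 2. So
\[
0\ \le\ \ind(u)=(s-1)+2-\sum_{i=1}^s\czm(\gamma_i)=1-\sum_{i=1}^s\bigl(\czm(\gamma_i)-1\bigr).
\]
By Lemma \ref{atleast2}, each term of the last sum is at least 1. Thus $s=1$ and $\czm(\gamma_1)=2$.
\end{proof}

\subsection{Proof of Proposition \ref{alternative}}

\textbf{The nondegenerate case.} Assume that all closed orbits of action at most $3\calE$ are nondegenerate, and choose a generic admissible $J$. If some sequence in $\calM$ converges to a building as in Lemma \ref{compact}, then Lemma \ref{exactly2} gives (A).

Suppose no sequence does. By Lemma \ref{compact}, the discs in $\calM$ whose boundaries avoid $U$ form a compact set. The connected 1-manifold $\calM$ has one end made of the small discs at $e_+$, so it is an open interval. By Lemma \ref{facts}(c), its other end must be made of the small discs at a second singular point. So $F$ is a sphere.

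Parametrize the discs continuously, project them to $Y$, and add the two constant discs at $e_\pm$. This gives a continuous map $\Phi:B^3\to Y$. Its restriction to $\partial B^3$ is a family of loops in $F$ of winding number one, which starts at $e_+$ and ends at $e_-$. So this restriction is a map of degree $\pm1$ onto $F$. By Lemma \ref{avoid}, the image of $\Phi$ misses $K$. This proves (B).

\medskip
\noindent\textbf{The general case.} We approximate $\lambda$ without disturbing $K$. A minimal set either is a closed orbit or is disjoint from all closed orbits. The union $Z$ of the closed orbits of action at most $3\calE+2$ is compact. So the nonperiodic minimal sets in $K$ have a closed neighborhood $N$ disjoint from $Z$.

The usual local perturbation argument, as in \cite[\S6]{HWZ98}, gives functions $f_n\to1$ in $C^\infty$ with the following properties.
\begin{enumerate}[(1)]
\item $f_n=1$ on $N$, and on fixed small charts (\ref{flat}) around the singular points of $F$.
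\item $f_n=1$ and $df_n=0$ along the closed orbits contained in $K$.
\item All closed orbits of $\lambda_n=f_n\lambda$ of action at most $3\calE+1$ are nondegenerate.
\end{enumerate}
Conditions (1) and (2) do not obstruct (3). Indeed, the covers of the closed orbits in $K$ are made nondegenerate by changing the Hessian of $f_n$ along them. For a sufficiently small perturbation, every other orbit in (3) lies near $Z$. It therefore avoids $N$, and it is not contained in the small charts, so it passes through the region where $f_n$ may be chosen freely.

The surface $F$ is standard for $\lambda_n$, and $K$ is invariant under the Reeb flow of $\lambda_n$. Conclusion (B) does not involve the contact form. So if (B) fails, the nondegenerate case gives unit orbits $\gamma_n$ of $\lambda_n$, for all large $n$, of action at most $3\int_F|d\lambda_n|$.

A subsequence converges to a closed orbit $\gamma$ of $\lambda$ of action at most $3\calE$. For large $n$, attach a thin annulus from $\gamma_n$ to $\gamma$ to the spanning disc of $\gamma_n$. The rotation numbers of $\gamma$ with respect to the resulting discs tend to 1, by continuity of the translation number. They also differ from one another by integers. So they equal 1 for large $n$, and $\gamma$ is a unit orbit. \qed

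\section{Spheres and trapped trajectories}\label{spheres}

We use the following facts about a closed orientable 3-manifold $M$. They are consequences of the sphere theorem and of geometrization; see \cite{AFW}.
\begin{enumerate}[(T1)]
\item $\pi_1(M)$ is residually finite. Hence for every compact set $C\subset\Mt$ there is a finite cover $Y\to M$ such that the projection $p:\Mt\to Y$ is injective on $C$.
\item If $\pi_2(M)\ne0$, then $\Mt$ contains an embedded sphere which is not null-homotopic.
\item If $\pi_2(M)=0$, then $\Mt\cong S^3$ when $\pi_1(M)$ is finite, and $\Mt\cong\R^3$ otherwise.
\end{enumerate}
A unit orbit in a cover of $M$ projects to a unit orbit in $M$.

\begin{proof}[Proof of Theorem \ref{spherethm}]
No finite cover of $M$ has a unit orbit, so only alternative (B) of Proposition \ref{alternative} can occur in such a cover.

If the lift of $\xi$ were overtwisted, $\Mt$ would contain a standard disc by Lemma \ref{standard}. By (T1) this disc would embed in a finite cover, contradicting Proposition \ref{alternative}. So the lift is tight.

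Now let $S\subset\Mt$ be an embedded sphere, and let $\widetilde K\subset\Mt\setminus S$ be a finite, possibly empty, union of minimal sets. We claim that
\begin{equation}\label{claim}
S\ \text{is null-homotopic in}\ \Mt\setminus\widetilde K .
\end{equation}
By Lemma \ref{standard}, we can make $S$ standard by an isotopy in the complement of $\widetilde K$. Choose a finite cover $Y$ such that $p$ is injective on $S\cup\widetilde K$. Then $F=p(S)$ is a standard sphere, and $K=p(\widetilde K)$ is a finite union of minimal sets disjoint from it. By Proposition \ref{alternative}, $F$ is null-homotopic in $Y\setminus K$. The null-homotopy lifts to a null-homotopy of $S$ which avoids $p^{-1}(K)\supset\widetilde K$. This proves (\ref{claim}).

Taking $\widetilde K=\emptyset$ and using (T2), we get $\pi_2(M)=0$. So $\Mt$ is $S^3$ or $\R^3$ by (T3).

By Alexander's theorem, $S$ bounds one ball if $\Mt\cong\R^3$, and two balls if $\Mt\cong S^3$. Suppose the interior of each of these balls contains a nonempty compact invariant set. Choose a minimal set in each, and let $\widetilde K$ be their union. Then $S$ separates a point of $\widetilde K$ either from infinity or from another point of $\widetilde K$. So $S$ is nonzero in $H_2(\Mt\setminus\widetilde K)$, contradicting (\ref{claim}).
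\end{proof}

\begin{proof}[Proof of Theorem \ref{main} when $\pi_1(M)$ is infinite]
A hypertight form has no unit orbit, so (i) and (ii) exclude each other. Suppose there is no unit orbit. By Theorem \ref{spherethm}, $\Mt\cong\R^3$. Every compact subset of $\R^3$ lies inside a large round sphere, so the lifted flow has no nonempty compact invariant set.

A half-trajectory staying in a compact set has a nonempty compact invariant limit set, so there is none. A contractible closed orbit lifts to a closed orbit in $\Mt$, so there is none of these either.
\end{proof}

\section{Twisting on the three-sphere}\label{twist}

A dynamically convex form has no unit orbit, so (i) and (iii) exclude each other. For the rest of the proof of Theorem \ref{main}, suppose that $\pi_1(M)$ is finite and that there is no unit orbit.

By Theorem \ref{spherethm}, $\Mt$ is the tight 3-sphere. Its closed orbits correspond to the contractible closed orbits of $M$, with the same rotation numbers. So we may assume $M=S^3$, and we must show that every closed orbit has $\rho>1$. Fix a global trivialization $\tau$ of $\xi$. It computes both $\rho$ and the self-linking number $\slk$.

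\subsection{A disc-like global surface of section}

We quote two results.

\begin{theorem}[Hofer-Wysocki-Zehnder \cite{HWZ96}]\label{unknotted}
A nondegenerate contact form $f\lambda$ on the tight 3-sphere has an unknotted simple closed orbit with $\slk=-1$ and $\czm\in\{2,3\}$. Its action is bounded above in terms of $\lambda$ and $\max f$.
\end{theorem}

\begin{theorem}[Hryniewicz-Salom\~ao {\cite[Theorem 1.7]{HS}}]\label{criterion}
Let $P$ be an unknotted simple closed orbit of a possibly degenerate contact form on the tight 3-sphere, with $\slk(P)=-1$ and $\rho(P)>1$. Suppose that no closed orbit in $S^3\setminus P$ with $\rho=1$ is contractible in $S^3\setminus P$. Then $P$ bounds a disc which is a global surface of section.
\end{theorem}

\begin{lemma}\label{binding}
There is a simple closed orbit $P$ with $1<\rho(P)\le2$ which bounds a disc-like global surface of section.
\end{lemma}

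\begin{proof}
Apply Theorem \ref{unknotted} to nondegenerate forms $f_n\lambda\to\lambda$, obtaining orbits $P_n$. A subsequence converges to the $m$-fold cover $P^m$ of a simple orbit $P$ of $\lambda$. We have $1\le\rho(P^m)\le2$, and $\rho(P^m)\ne1$ because there is no unit orbit.

Suppose $m\ge2$. For large $n$, the orbit $P_n$ is a closed braid with $m$ strands in a thin tube around $P$. For $0<i<m$, consider the vector in the normal disc which joins a strand to the strand reached $i$ turns later. It returns to itself after $m$ turns. After normalizing and passing to a subsequence, it converges to a nonzero periodic solution of the linearized flow along $P^m$. So its winding number relative to $\tau$ equals $\rho(P^m)$ for large $n$. This number is an integer in $(1,2]$, hence is 2.

The writhe of the braid relative to $\tau$ is the sum of these $m-1$ winding numbers. Pushing $P_n$ off itself along $\tau$, we find
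\[
-1=\slk(P_n)=m^2\slk(P)+2(m-1).
\]
So $m^2$ divides $2m-1$, which is impossible for $m\ge2$.

Hence $m=1$, and $P$ is transversely isotopic to $P_n$ for large $n$. So $P$ is unknotted, $\slk(P)=-1$ and $1<\rho(P)\le2$. Since there is no unit orbit, Theorem \ref{criterion} applies.
\end{proof}

Replace $P$ by its unit normal bundle. The result is a solid torus $V$, to which the flow extends smoothly. Linking with $P$ defines a generator of $H^1(V)$, and this class is positive on every invariant probability measure. For measures in the interior, this holds because every trajectory returns to the global surface of section. For measures on $\partial V$, it holds because the rotation number of $P$ in the Seifert framing is $\rho(P)+\slk(P)>0$.

By Schwartzman's theorem, $V$ fibers over the circle with disc fibers transverse to the flow; see \cite{Sc, Hr} and compare \cite[\S2.3]{FH}. Identify $V$ with $D\times\R/\Z$ so that the circles $\{z\}\times\R/\Z$ with $z\in\partial D$ are meridians of $P$. The flow then gives an isotopy of the closed disc $D$ from the identity to the return map $\varphi$. This map preserves $d\lambda$, which is an area form of finite area in the interior of $D$.

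For an interior fixed point $z$ of $\varphi^k$, let $\rot(z)$ be the translation number of the derivative along the $k$-fold iterated isotopy. We need two properties.
\begin{enumerate}[(R1)]
\item The boundary rotation number of the isotopy is positive. This is because the flow on $\partial V$ advances along $P$, and $P$ is the oriented boundary of $D$.
\item The closed orbit through $z$ which makes $k$ turns has $\rho=k+\rot(z)$. To see this, compare the product trivialization of $TV/\R R$ with $\tau$. They differ by a map $V\to S^1$, whose degree can be computed on a meridian of $P$. There the radial vector is constant in the product trivialization, and turns once positively relative to $\tau$. So the degree is one.
\end{enumerate}

\subsection{Rotation numbers of fixed points}

\begin{lemma}\label{ivt}
Let $f$ be a diffeomorphism of the closed disc $D$ which preserves an area form of finite area on the interior. Fix an isotopy from the identity to $f$, and let $j\in\Z$. Suppose that the boundary rotation number is greater than $j$, and that some interior fixed point $x$ has $\rot(x)<j$. Then some interior fixed point has $\rot=j$.
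\end{lemma}

\begin{proof}
Composing the isotopy with $-j$ full rotations, we may assume $j=0$. Suppose that no interior fixed point has $\rot=0$. At a boundary fixed point, $\rot$ equals the boundary rotation number, so it is nonzero there too.

Call a finite set of interior fixed points \textbf{unlinked} if the isotopy can be deformed, relative to its endpoints, so as to fix this set pointwise. If $X$ is unlinked and $z\notin X$ is an interior fixed point whose trajectory is contractible in $D\setminus X$, then $X\cup\{z\}$ is unlinked. This follows from homotopy lifting for the map which evaluates at $z$ a diffeomorphism fixing $X$. In particular $\{x\}$ is unlinked.

Blow up $x$. We obtain an area-preserving map of a closed annulus, with a lift whose boundary rotation numbers have opposite signs. By the Poincar\'e-Birkhoff theorem, it has an interior fixed point $y$ with contractible trajectory. So $\{x,y\}$ is unlinked.

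From now on we do not use the area form. Perturb $f$ slightly, keeping $x$ and $y$ fixed, so that it has finitely many fixed points. By compactness, it is still true that no fixed point has $\rot=0$, that the boundary rotation number is positive, and that $\{x,y\}$ is unlinked.

Let $X\supset\{x,y\}$ be a maximal unlinked set, and let $\Sigma$ be the disc blown up at $X$. Then $f$ induces a diffeomorphism of $\Sigma$ with an isotopy to the identity. The fixed points with contractible trajectories form a Nielsen class. By homotopy invariance, its index is that of the identity map, namely
\[
\chi(\Sigma)=1-\#X\neq0 ;
\]
see \cite{Ji}. So there is a fixed point $z\in\Sigma$ with contractible trajectory.

If $z$ lies on $\partial\Sigma$, its trajectory is a loop in a boundary circle. The degree of this loop is the rotation number at a point of $X$, or the boundary rotation number of $D$. It is nonzero, so the loop is not contractible in $\Sigma$. Hence $z$ is an interior point. Then $X\cup\{z\}$ is unlinked, contradicting maximality.
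\end{proof}

\subsection{End of the proofs}

\begin{proof}[Proof of Theorem \ref{main} when $\pi_1(M)$ is finite]
Suppose that some closed orbit $\gamma$ has $\rho(\gamma)\le1$. Since there is no unit orbit, $\rho(\gamma)<1$. So $\gamma$ is not a cover of $P$, and it corresponds to an interior fixed point $x$ of $\varphi^k$ for some $k\ge1$.

Put $j=1-k\le0$. By (R2), $\rot(x)<j$. By (R1), the boundary rotation number of $\varphi^k$ is positive, so it is greater than $j$. Lemma \ref{ivt} gives an interior fixed point of $\varphi^k$ with $\rot=1-k$. By (R2), the corresponding closed orbit has $\rho=1$. This is a unit orbit, a contradiction. Hence $\lambda$ is dynamically convex.
\end{proof}

\begin{proof}[Proof of Corollary \ref{separated}]
Let $\beta$ be the first contractible cover of a simple orbit. The index of $\beta^k$ increases by 4 at each step, so $\rho(\beta)=2$. Every contractible orbit is a cover of such a $\beta$, so there is no unit orbit.

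If $\pi_1(M)$ is infinite, Theorem \ref{main} shows that the form is hypertight. If $\pi_1(M)$ is finite, then $\Mt$ is the tight 3-sphere by Theorem \ref{spherethm}. Theorem \ref{unknotted} gives a simple orbit in $\Mt$ with $\czm\in\{2,3\}$. It projects to the first contractible cover $\beta$ of a simple orbit of $M$. But $\rho(\beta)=2$ means that $\czm(\beta)=4$. So the case of finite fundamental group does not occur.
\end{proof}

\end{document}
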